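\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Lem}[thm]{Lemma}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Dfn}[thm]{Definition}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\CA}{$C^*$-algebra}
\newcommand{\tr}{{\rm TR}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\T}{{\rm T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dt}{\delta}
\newcommand{\af}{\alpha}
\newcommand{\id}{{\rm id}}

\title{Rokhlin automorphisms and the tracial rank of crossed products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a unital separable simple \CA\ with $\tr(A)=0$. We show that every strongly outer automorphism $\af$ of $A$ has the tracial Rokhlin property, with no assumption on the traces, nuclearity or $\mathcal Z$-stability. We then prove that $\tr(A\rtimes_\af\Z)=0$ if $\af$ is recurrent modulo inner automorphisms, or if $A$ is exact and satisfies the UCT. Without a further hypothesis the conclusion is false: we construct an example with a unique trace and exact cyclic Rokhlin towers whose crossed product is not MF. It follows that the hyperfinite ${\rm II}_1$ factor is not MF. Tracial rank one is preserved by recurrent automorphisms with the tracial Rokhlin property, but not by all Rokhlin automorphisms, even of AH-algebras.
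\end{abstract}

\section{Introduction}

A noncommutative Rokhlin lemma is the basis of Connes' classification of automorphisms of the hyperfinite ${\rm II}_1$ factor $\cR$ (\cite{C}). Kishimoto developed its counterpart for simple \CA s (\cite{Ks1}, \cite{Ks2}). He conjectured that simple $A{\mathbb T}$-algebras of real rank zero are closed under crossed products by sufficiently outer, approximately inner automorphisms. Osaka and Phillips introduced the tracial Rokhlin property. They proved that it preserves real rank zero, stable rank one and comparison, taken together (\cite{OP}), and that it is equivalent to strong outerness when $\tr(A)=0$ and $A$ has a unique trace (\cite{OP2}).

Lin and Osaka approached Kishimoto's conjecture through the tracial rank (\cite{LO}). Their Theorem 2.9 states that crossed products by automorphisms with the tracial cyclic Rokhlin property preserve each of the conditions $\tr\le1$ and $\tr=0$. They applied it to automorphisms with an approximately inner power, assuming either the tracial Rokhlin property, or uniform outerness together with a unique trace. Lin later posed the preservation of tracial rank zero as a problem (\cite[P1]{LnR}). He proved it for nuclear algebras satisfying the Universal Coefficient Theorem (UCT), when $\af$ has the tracial cyclic Rokhlin property and a power of $\af$ is trivial in $KL$.

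We prove three positive results. First, if $\tr(A)=0$, then the tracial Rokhlin property is equivalent to strong outerness, whatever the trace space (Theorem \ref{TRok}). Second, if $\tr(A)\le1$ and $\af$ has the tracial Rokhlin property and is recurrent, then $\tr(A\rtimes_\af\Z)\le\tr(A)$ (Theorem \ref{TRec}). Recurrence means that arbitrarily high powers of $\af$ are close to inner automorphisms on any given finite set. Third, for $\tr(A)=0$ and any strongly outer $\af$, we give a necessary and sufficient condition for $\tr(A\rtimes_\af\Z)=0$, which can be checked one extreme trace at a time. For exact $A$ it says that these traces are quasidiagonal (Theorem \ref{TCrit}). Thus \emph{if $A$ is exact, satisfies the UCT and has tracial rank zero, then so does its crossed product by every strongly outer automorphism} (Corollary \ref{CExact}). This removes the unique trace, the approximately inner power and the nuclearity from the tracial rank conclusion of \cite[Theorem 3.5]{LO}.

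One would like to have no hypothesis beyond a Rokhlin property. We show that this is impossible. Theorem \ref{TEx0} gives an algebra of tracial rank zero and an automorphism with exact cyclic Rokhlin towers whose crossed product has no approximate matrix representations. This answers Lin's problem in the negative. Theorem \ref{TEx1} gives an AH-algebra with $\tr\le 1$ and such an automorphism whose crossed product has infinite tracial rank. So both assertions of \cite[Theorem 2.9]{LO} are false as stated. (Its proof asserts that $pwp$ lies in the algebra generated by $e_1Ae_1$ and $e_2we_1$, but that algebra does not contain $e_1we_2$.) Theorem \ref{TRec} supplies a proof of the tracial rank assertions which \cite{LO} derives from it for automorphisms with an approximately inner power. The first example also shows that $\cR$ is not MF, which strengthens Ozawa's theorem that $\cR$ is not quasidiagonal (\cite{Oz}).

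For nuclear algebras much of the positive theory is accessible through classification. Rokhlin towers for strongly outer actions were obtained under restrictions on the traces in \cite{MS1} and \cite{GHV}; see also \cite{ELNW}. Equivariant $\mathcal Z$-stability without such restrictions was recently proved in \cite{OAI} and extended by Gardella (\cite{Ga}), whose tracial result also covers non-nuclear $\mathcal Z$-stable algebras. Section 2 shares with those two papers the use of many independent central copies, but replaces Gaussian variables by a tiling argument in the manner of Ornstein and Weiss (\cite{OW}). Section 3 uses Berg's technique (\cite{Be}), much as in \cite{LP}. Section 4 adapts the partitions of unity of \cite{CETWW} and the excision argument of Matui and Sato (\cite{MS2}). Closely related results on locally finite dimensional traces are in \cite{Br} and \cite{MA}. The inductive limits in Section 5 follow Goodearl (\cite{Go}) and Dadarlat (\cite{Da}). The use of property (T) there comes from Wassermann (\cite{Wa}), and is close to its use in \cite{Oz} and in the recent constructions of non-MF groups from self-embeddings of Kazhdan groups.

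We do not know whether the UCT can be removed from Corollary \ref{CExact}; see Remark \ref{RUCT}.

\section{The Rokhlin properties}

Apart from matrix algebras, simple \CA s are assumed to be infinite dimensional. We fix the following notation for a unital \CA\ $A$ and $\af\in\Aut(A)$.

\begin{itemize}
\item[(i)] $\T(A)$ is the tracial state space, and $\|x\|_{2,\tau}=\tau(x^*x)^{1/2}$. We write $[p]\le[a]$ if the projection $p$ is equivalent to a projection in $\overline{aAa}$.
\item[(ii)] In $A\rtimes_\af\Z$, the canonical unitary $u$ satisfies $uau^*=\af(a)$, and $E$ is the canonical expectation onto $A$.
\item[(iii)] Let $\F\subset A$ be finite. A finite dimensional subalgebra $D$ with unit $p$ is an \emph{$(\F,\ep)$-model} if for each $x\in\F$ there is $d\in D$ with $\|xp-d\|<\ep$ and $\|px-d\|<\ep$. Contractions in $D'\cap pAp$ then commute with $\F$ to within $2\ep$.
\item[(iv)] $A_\omega$ is the norm ultrapower. A \emph{limit trace} is a trace $(x_k)\mapsto\lim_\omega\tau_k(x_k)$ with $\tau_k\in\T(A)$. The ideal $J_A$ consists of the $x$ with $\tau(x^*x)=0$ for all limit traces. A \emph{diagonal argument} is an application of Kirchberg's $\ep$-test (\cite[Lemma 3.1]{KR}).
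\item[(v)] A separable $\af$-invariant \CA\ $S$ with $A\subset S\subset A_\omega$ is called \emph{admissible}. We let $\T_S$ be the set of tracial states on $A_\omega\cap S'$ of the form $\tau(x\,\cdot\,)/\tau(x)$, where $\tau$ is a limit trace, $x\in S_+$ and $\tau(x)>0$. This set is $\af$-invariant.
\end{itemize}

\begin{Dfn}[\cite{Lntr}]
A unital simple \CA\ $A$ has $\tr(A)\le k$ if, for every finite $\F\subset A$, $\ep>0$ and nonzero $a\in A_+$, there is a subalgebra $D$ with unit $p$ such that $\|[p,x]\|<\ep$ and ${\rm dist}(pxp,D)<\ep$ for $x\in\F$, and $[1-p]\le[a]$. Here $D$ is a finite direct sum of corners of matrix algebras over connected finite CW complexes of dimension at most $k$.
\end{Dfn}

\begin{Dfn}[\cite{OP}, \cite{LO}]
The automorphism $\af$ has the \emph{tracial Rokhlin property} if, for every finite $\F\subset A$, $\ep>0$, $n\ge1$ and nonzero $a\in A_+$, there are mutually orthogonal projections $e_0,\dots,e_n\in A$ such that
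\begin{itemize}
\item[(1)] $\|\af(e_j)-e_{j+1}\|<\ep$ for $0\le j<n$;
\item[(2)] $\|[e_j,x]\|<\ep$ for $x\in\F$ and all $j$;
\item[(3)] $[1-\sum_je_j]\le[a]$.
\end{itemize}
It has the \emph{tracial cyclic Rokhlin property} if one can also arrange $\|\af(e_n)-e_0\|<\ep$. It has \emph{exact cyclic towers} if one can arrange $\af(e_j)=e_{j+1}$ for all $j$ modulo $n+1$, and $\sum_je_j=1$.
\end{Dfn}

\begin{Dfn}
The automorphism $\af$ is \emph{strongly outer} if, for every $m\ne0$ and every $\af^m$-invariant $\tau\in\T(A)$, the extension of $\af^m$ to $\pi_\tau(A)''$ is outer. This holds if all nonzero powers of $\af$ are uniformly outer in Kishimoto's sense (\cite[Lemma 4.4]{Ks1}).
\end{Dfn}

\begin{Remark}\label{RFacts}
Let $A$ be unital, separable and simple. If $\tr(A)\le1$, then nonzero hereditary subalgebras contain nonzero projections, and the order on projections over $A$ is determined by traces. Corners of matrix algebras over $A$ have the same tracial rank as $A$. If $\tr(A)=0$, then $A$ has real rank zero and stable rank one, and $K_0(A)$ has dense image in ${\rm Aff}(\T(A))$. See \cite{Lntr} and \cite{Lnbk}.

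If $\af$ has the tracial Rokhlin property, then its nonzero powers are outer, so $A\rtimes_\af\Z$ is simple (\cite{Ks0}). If also $\tr(A)=0$, then $A\rtimes_\af\Z$ has real rank zero and the order on its projections is determined by traces (\cite{OP}).
\end{Remark}

\begin{Remark}[Reindexing]\label{RIndex}
Suppose that finitely many elements of $A_\omega\cap A'$ satisfy conditions of the forms $\|y\|\le c$ and ``$\sigma(y)\ge0$ for all $\sigma\in\T_A$'', where $y$ is a $*$-polynomial in these elements and their translates. Then, for every admissible $S$, there are elements of $A_\omega\cap S'$ satisfying the same conditions with $\T_S$ in place of $\T_A$.

Indeed, for self-adjoint $y=(y_k)$ the second condition says that
$$
\lim_\omega\ \min_{\tau\in\T(A)}\tau(xy_k)\ge0\quad\text{for each }x\in A_+.
$$
At the $k$-th coordinate, choose a term of the given sequences adapted to the $k$-th coordinates of the first $k$ members of a dense sequence in $S_+$.
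\end{Remark}

For the rest of this section $A$ is unital, separable and simple, with $\tr(A)=0$.

\begin{Lem}\label{LBasic}
\begin{itemize}
\item[(1)] For $0<\dt<1$ and admissible $S$, there is a projection $\xi\in A_\omega\cap S'$ with $\sigma(\xi)=\dt$ for all $\sigma\in\T_S$.
\item[(2)] Let $a_1,\dots,a_m\in A_+$ satisfy $\min_l\tau(a_l)<\ep$ for all $\tau\in\T(A)$. There are mutually orthogonal projections $q_l\in A_\omega\cap A'$ with $1-\sum_lq_l\in J_A$ and $\tau(\sum_lq_la_l)\le\ep$ for all limit traces.
\item[(3)] Let $e$ be a projection and $y$ a positive element in $A_\omega\cap A'$, and let $\gamma>0$. There is a projection $f\le e$ in $A_\omega\cap A'$ with $\|fyf\|\le\gamma$ and $\sigma(f)\ge\sigma(e)-\sigma(ey)/\gamma$ for all $\sigma\in\T_A$.
\end{itemize}
\end{Lem}

\begin{proof}
Choose $(\F_k,1/k)$-models $D_k$ with units $p_k$, where the $\F_k$ increase to a dense set and $\tau(1-p_k)<1/k$ for all $\tau\in\T(A)$.

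(1) Let $e^s_{ij}$ be matrix units of $D_k$. Choose projections $r_s\le e_{11}^s$ with $|\tau(r_s)-\dt\tau(e^s_{11})|\le\tau(e^s_{11})/k$ for all $\tau$, and put $\xi_k=\sum_{s,i}e^s_{i1}r_se^s_{1i}$. Then $\xi_k$ commutes with $D_k$, and $|\tau(\xi_kd)-\dt\tau(d)|\le\|d\|/k$ for $d\in D_k$. So $(\xi_k)$ works for $S=A$. Now reindex.

(2) Let $\kappa_k\colon A\to D_k$ be compression by $p_k$ followed by a conditional expectation. Then $\|\kappa_k(a)-p_kap_k\|\to0$ for $a\in A$. If $t_k\in\T(D_k)$, every cluster point of $t_k\circ\kappa_k$ is a trace on $A$. Hence, for large $k$, each simple summand of $D_k$ can be assigned an index $l$ such that $\kappa_k(a_l)$ has normalized trace less than $\ep$ in that summand. Let the $k$-th term of $q_l$ be the sum of the units of the summands assigned to $l$.

(3) For fixed $k$, the algebra $D_k'\cap p_kA_\omega p_k$ has real rank zero and contains $p_ke$ and $p_ky$. Approximate $p_keye$, in the corner cut out by $p_ke$, by an element with finite spectrum. This splits $p_ke$ into projections $f_k,g_k$ commuting with $D_k$, with $\|f_kyf_k\|\le\gamma+1/k$ and $g_kyg_k\ge(\gamma-1/k)g_k$. A diagonal argument gives orthogonal projections $f,g\le e$ in $A_\omega\cap A'$ with $e-f-g\in J_A$, $\|fyf\|\le\gamma$ and $gyg\ge\gamma g$. Then $\gamma\sigma(e-f)=\gamma\sigma(g)\le\sigma(gy)\le\sigma(ey)$.
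\end{proof}

\begin{Lem}\label{LMark}
Let $\af$ be strongly outer, let $D\subset A$ be finite dimensional with unit $p$, and let $N\ge1$ and $\ep>0$. There are finitely many mutually orthogonal projections $P_\nu\in D'\cap pA_\omega p$ such that $p-\sum_\nu P_\nu\in J_A$ and
$$
\Big\|\sum_\nu P_\nu\af^j(P_\nu)\Big\|_{2,\tau}\le\ep\qquad(1\le j\le N)
$$
for all limit traces $\tau$.
\end{Lem}

\begin{proof}
Fix $\tau\in\T(A)$ and put $\bar\tau=\frac13\sum_{k\in\Z}2^{-|k|}\tau\circ\af^k$. Then $\af$ extends to $M=\pi_{\bar\tau}(A)''$. If $\af^j$ were inner on a nonzero invariant central summand $Mz$, the normalization of $\bar\tau(z\,\cdot\,)$ would contradict strong outerness. So $\af^j$ is properly outer on $M$ for $j\neq0$.

By \cite[Theorem 1.2.1]{C}, if $\theta$ is properly outer, every nonzero projection dominates nonzero projections $r$ with $\|r\theta(r)\|$ arbitrarily small. Apply this repeatedly to automorphisms ${\rm Ad}\,v\circ\af^j$. Since unitaries span $M$, we can make $\|ra\af^j(r)\|$ arbitrarily small for finitely many given $a\in M$ and all $1\le j\le N$. Take $r\le e^s_{11}$ and $a=e^s_{1i}\af^j(e^s_{k1})$, where $e^s_{ik}$ are matrix units of $D$, and put $P=\sum_ie^s_{i1}re^s_{1i}$. We see that every nonzero projection in $D'\cap pMp$ dominates a nonzero projection $P$ of that algebra with $\max_{1\le j\le N}\|P\af^j(P)\|$ arbitrarily small.

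Exhaust $p$ by such projections, keep finitely many, and combine the rest into one projection of small trace. This gives a finite partition $\{P_i\}$ of $p$ for which the elements $y_j=\sum_iP_i\af^j(P_i)$ are as small as we please in $\|\cdot\|_{2,\bar\tau}$. The algebra $D'\cap pAp$ has real rank zero and is weakly dense in $D'\cap pMp$, so we may take the partition in $D'\cap pAp$. Since $\tau\le3\bar\tau$, we may assume $\tau(\sum_{j=1}^Ny_jy_j^*)<\ep^2$.

By compactness of $\T(A)$, finitely many such partitions $\{P_{l,i}\}_i$, with associated elements $y_{l,j}$, serve all traces. Apply Lemma \ref{LBasic}(2) to $a_l=\sum_jy_{l,j}y_{l,j}^*$ and $\ep^2$, and let the $P_\nu$ be the projections $q_lP_{l,i}$. Then $\sum_\nu P_\nu\af^j(P_\nu)=\sum_lq_ly_{l,j}\af^j(q_l)$. The square of its $2$-norm is at most $\tau(\sum_lq_la_l)\le\ep^2$.
\end{proof}

\begin{Lem}\label{LSparse}
Let $\af$ be strongly outer, $0<\dt<1$ and $N\ge1$. There is a projection $e\in A_\omega\cap A'$ with $\sigma(e)=\dt$ and $\sigma(e\af^j(e))=\dt^2$ for $1\le j\le N$ and all $\sigma\in\T_A$.
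\end{Lem}

\begin{proof}
Let $D$ be an $(\F,\ep)$-model whose unit $p$ has $\tau(1-p)<\ep^2$ for all $\tau$. Take $P_1,\dots,P_L$ from Lemma \ref{LMark}, and put $y_j=\sum_\nu P_\nu\af^j(P_\nu)$. Let $S_0$ be an admissible algebra containing the $P_\nu$. Inductively choose $\xi_\nu\in A_\omega\cap S_{\nu-1}'$ by Lemma \ref{LBasic}(1), and an admissible $S_\nu$ containing $S_{\nu-1}$ and $\xi_\nu$. Then $\tau(x\af^j(\xi_\nu))=\dt\tau(x)$ for all $j\in\Z$, $x\in S_{\nu-1}$ and limit traces $\tau$.

The projection $e=\sum_\nu P_\nu\xi_\nu$ lies in $D'\cap pA_\omega p$. For $x\in A$ we have $\tau(xe)=\dt\tau(xp)$. If $\mu\ne\nu$, removing first the $\xi$ with the larger index gives
$$
\tau\big(xP_\nu\xi_\nu\,\af^j(P_\mu\xi_\mu)\big)=\dt^2\tau\big(xP_\nu\af^j(P_\mu)\big).
$$
The terms of $e\af^j(e)$ with $\mu=\nu$ add up to $ey_j\af^j(e)$. Therefore
$$
\tau(xe\af^j(e))=\dt^2\tau\big(x(p\af^j(p)-y_j)\big)+\tau\big(xey_j\af^j(e)\big),
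$$
which is within $4\ep\|x\|$ of $\dt^2\tau(x)$. A diagonal argument finishes the proof.
\end{proof}

\begin{Prop}\label{PTower}
Let $\af$ be strongly outer, $n\ge2$, and $S$ admissible. There is a projection $e\in A_\omega\cap S'$ such that $e\af^j(e)=0$ for $0<j<n$, and $\tau(xe)=\tau(x)/n$ for all $x\in S$ and all limit traces $\tau$.
\end{Prop}

\begin{proof}
By reindexing we may assume $S=A$. Throughout, $\sigma$ ranges over $\T_A$. Fix $0<\eta<1$ and an integer $K\ge2$, and put $N=nK$.

\emph{Step 1: a tall tower of small trace.} Choose $0<\gamma<1$ so that any $N+1$ projections in a \CA\ whose pairwise products have norm at most $\sqrt\gamma$ are within $\eta/2N$ of mutually orthogonal projections. Take $e$ from Lemma \ref{LSparse} with $\dt=\eta\gamma/N$. Apply Lemma \ref{LBasic}(3) with $y=\sum_{j=1}^N\af^j(e)$. We obtain $f\le e$ with $\|f\af^j(f)\|\le\sqrt\gamma$ for $1\le j\le N$, and $(1-\eta)\dt\le\sigma(f)\le\dt$.

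Choose mutually orthogonal projections $f_0,\dots,f_N\in A_\omega\cap A'$ with $\|f_j-\af^j(f)\|\le\eta/2N$. They satisfy the same trace bounds as $f$. Put $t=\sum_{j=0}^Nf_j$ and $b=\sum_{i=1}^{K-1}f_{in}$. For $0<|j|<n$, the projection $\af^j(b)$ is within $\eta$ of $\sum_if_{in+j}\le t-b$. So $b\le t$ and
\begin{equation}\label{eBT}
\|\af^j(b)(1-t+b)\|\le\eta\quad(0<|j|<n),\qquad
\sigma(b)\ge\lambda\sigma(t),\qquad\sigma(t)\ge c,
\end{equation}
where $\lambda=(1-\eta)(K-1)/(nK+1)$ and $c=(1-\eta)\dt>0$.

\emph{Step 2: filling.} Choose $L$ with $(1-c)^L<\eta$, and put $S_0=A$. By reindexing, choose successively projections $b_k\le t_k$ in $A_\omega\cap S_{k-1}'$ satisfying (\ref{eBT}) for all traces in $\T_{S_{k-1}}$, and an admissible $S_k$ containing $S_{k-1}$, $b_k$ and $t_k$. Put
$$
r_0=1,\qquad r_k=r_{k-1}(1-t_k),\qquad g_k=r_{k-1}b_k,\qquad g=\sum_{k=1}^Lg_k .
$$
The $g_k$ are mutually orthogonal projections. Since $r_{k-1}\in S_{k-1}\cap A'$, we have $\sigma(g_k)\ge\lambda\sigma(r_{k-1}-r_k)$ and $\sigma(r_k)\le(1-c)\sigma(r_{k-1})$. Hence $\sigma(g)\ge\lambda(1-\eta)$.

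We also have $g_k\le b_k$ and $\sum_{l\ge k}g_l\le1-t_k+b_k$. So (\ref{eBT}) gives
$$
\sigma\Big(\af^j(g_k)\sum_{l\ge k}g_l\Big)\le\eta^2\sigma(\af^j(g_k))\qquad(0<|j|<n).
$$
Summing over $k$ bounds the terms $\sigma(g_l\af^j(g_k))$ with $l\ge k$ by $\eta^2$ in total. The same estimate for $-j$ and $\sigma\circ\af^j$ bounds the terms with $l<k$. Thus $\sigma(g\af^j(g))\le2\eta^2$.

\emph{Step 3: orthogonality.} Apply Lemma \ref{LBasic}(3) to $g$ and $y=\sum_{j=1}^{n-1}\af^j(g)$, with $\eta$ in place of $\gamma$. We obtain a projection $g'$ with $\|g'\af^j(g')\|\le\sqrt\eta$ for $0<j<n$, and $\sigma(g')\ge\lambda(1-\eta)-2n\eta$. Let $\eta\to0$ and $K\to\infty$. A diagonal argument gives a projection $e\in A_\omega\cap A'$ with $e,\af(e),\dots,\af^{n-1}(e)$ mutually orthogonal and $\sigma(e)\ge1/n$ for all $\sigma$. As $\T_A$ is $\af$-invariant, equality holds.
\end{proof}

\begin{thm}\label{TRok}
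Let $A$ be a unital separable simple \CA\ with $\tr(A)=0$, and let $\af\in\Aut(A)$. The following are equivalent:
\begin{itemize}
\item[(1)] $\af$ has the tracial Rokhlin property.
\item[(2)] $A\rtimes_\af\Z$ has real rank zero.
\item[(3)] Every tracial state $\tau$ on $A\rtimes_\af\Z$ satisfies $\tau=\tau\circ E$.
\item[(4)] $\af$ is strongly outer.
\end{itemize}
\end{thm}

\begin{proof}
(1)$\Rightarrow$(2) is in Remark \ref{RFacts}.

(2)$\Rightarrow$(3). The dual automorphisms are homotopic to the identity, so they preserve the trace of every projection. Projections span a dense subspace, so every trace is invariant under the dual action.

(3)$\Rightarrow$(4). Suppose that $m>0$, that $\tau$ is $\af^m$-invariant, and that a unitary $v\in\pi_\tau(A)''$ implements $\af^m$. Then $\tau'(au^{mk})=\tau(av^k)$ defines a trace on $B_m=C^*(A,u^m)$. With $E_m$ the canonical expectation onto $B_m$, the state
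$$
\tilde\tau=\frac1m\sum_{j=0}^{m-1}\tau'\circ E_m\circ{\rm Ad}\,u^j
$$
is a trace on $A\rtimes_\af\Z$, and $\tau'\le m\tilde\tau$ on $B_m$. So $\tau'$ is a bounded functional on $L^2(B_m,\tilde\tau)$. By (3) the subspaces $Au^{mk}$ are mutually orthogonal. Hence $\sup_{\|a\|\le1}|\tau'(au^{mk})|\to0$ as $k\to\infty$. By Kaplansky's density theorem this supremum equals $1$, a contradiction.

(4)$\Rightarrow$(1). Take $e$ from Proposition \ref{PTower} with $S=A$. Then $1-\sum_{j<n}\af^j(e)\in J_A$. Lift the $\af^j(e)$ to mutually orthogonal projections, and use comparison in $A$.
\end{proof}

\section{Recurrent automorphisms}

\begin{Dfn}
An automorphism $\af$ of a unital \CA\ $A$ is \emph{recurrent} if, for every finite $\F\subset A$ and $\ep>0$, there are arbitrarily large $n$ for which some unitary $w\in A$ satisfies $\|\af^{-n}(x)-wxw^*\|<\ep$ for all $x\in\F$.
\end{Dfn}

An automorphism with an approximately inner power $\af^r$, $r\ge1$, is recurrent.

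\begin{thm}\label{TRec}
Let $A$ be a unital separable simple \CA\ with $\tr(A)\le1$. If $\af\in\Aut(A)$ is recurrent and has the tracial Rokhlin property, then $\tr(A\rtimes_\af\Z)\le\tr(A)$.
\end{thm}

\begin{proof}
Put $B=A\rtimes_\af\Z$. It suffices to verify the definition on sets $\F\cup\{u\}$ with $\F=\F^*\subset A$ finite. Let $\ep>0$ and let $b\in B_+$ be nonzero. By \cite[Theorem 4.2]{JO}, $\overline{bBb}$ contains a nonzero projection equivalent to one in $A$. So there are mutually orthogonal nonzero projections $r_1,r_2,r_3\in A$ with $[r_1+r_2+r_3]\le[b]$.

Choose $m$ with $\pi/m<\ep$. Then choose $n$ and a unitary $w\in A$ such that $n\tau(r_2)>m+1$ for all $\tau\in\T(A)$ and
\begin{equation}\label{eRec}
\|\af^{-n}(x)w-wx\|<\ep/m\qquad\Big(x\in\bigcup_{0\le j<m}\af^{-j}(\F)\Big).
\end{equation}
By comparison, $1_{m+1}$ is subequivalent to $\bigoplus_{j=0}^{n-1}\af^{-j}(r_2)$. Thus there are rows $Z_j\in M_{1,m+1}(A)$ with $\af^{-j}(r_2)Z_j=Z_j$ and $\sum_{j<n}Z_j^*Z_j=1_{m+1}$.

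Take a Rokhlin tower $e_0,\dots,e_{n+m}$ with tolerance $\dt$ and $[1-\sum_je_j]\le[r_1]$. We require $e=e_0$ to commute within $\dt$ with $w$, with the entries of the $Z_j$, and with $\af^{-j}(\F\cup\{r_2\})$ for $0\le j\le n+m$. Below, $\approx$ denotes an error which tends to zero with $\dt$. There is a unitary $U\approx u$ with $Ue_jU^*=e_{j+1}$ for $j<n+m$, and a unitary $w_0\approx ew$ in $eAe$. Put $\theta_j=\frac\pi2\min(j/m,1)$ and
$$
v_j=\sin\theta_j\,U^je+\cos\theta_j\,U^{j+n}w_0\qquad(0\le j<n).
$$
The second term vanishes for $j\ge m$, and $v_i^*v_j=\dt_{ij}e$. So $C=\sum_{i,j}v_iAv_j^*$ is a subalgebra isomorphic to $M_n(eAe)$, with unit $P=\sum_jv_jv_j^*$.

The elements $Uv_j-v_{j+1}$, for $j\le n-2$, have mutually orthogonal ranges and norms at most $\pi/2m$. Also $Uv_{n-1}=v_0w_0^*$. Hence the unitary $W=\sum_{j\le n-2}v_{j+1}v_j^*+v_0w_0^*v_{n-1}^*$ of $C$ satisfies $\|UP-W\|\le\pi/2m$. For small $\dt$ this gives $\|[u,P]\|<\ep$ and $\|PuP-W\|<\ep$.

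For $a\in\F$ and $x=\af^{-j}(a)$ we have
$$
av_j-v_jxe\approx\cos\theta_j\,U^{j+n}e\big(\af^{-n}(x)w-wx\big)e .
$$
By (\ref{eRec}), $\|aP-\sum_jv_j\af^{-j}(a)v_j^*\|<\ep$ for small $\dt$. As $\F=\F^*$, it follows that $\|[a,P]\|<2\ep$ and ${\rm dist}(PaP,C)<\ep$.

Next, $\sum_je_j-P$ is the sum of $e_{n+m}$ and the range projections of the partial isometries $\cos\theta_jU^je-\sin\theta_jU^{j+n}w_0$, for $j<m$. So it is equivalent to $e\otimes1_{m+1}$. The row $y=\sum_{j<n}U^jeZ_j$ satisfies $y^*y\approx e\otimes1_{m+1}$ and $r_2y\approx y$. Hence $[\sum_je_j-P]\le[r_2]$ in $B$ for small $\dt$.

Finally, choose a nonzero projection $e'\le e$ with $[e']\le[r_3]$. Since $\tr(C)=\tr(A)$, we may apply the definition of tracial rank in $C$ to the approximants found above and the projection $v_0e'v_0^*$. The resulting subalgebra $D$ approximates $\F\cup\{u\}$ to within a fixed multiple of $\ep$, and $[1-1_D]\le[r_1]+[r_2]+[r_3]\le[b]$.
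\end{proof}

Together with Theorem \ref{TRok}, this gives the following.

\begin{Cor}
Let $A$ be a unital separable simple \CA\ with $\tr(A)=0$. If $\af\in\Aut(A)$ is strongly outer and recurrent, then $\tr(A\rtimes_\af\Z)=0$. In particular, this holds if all nonzero powers of $\af$ are uniformly outer and one of them is approximately inner.
\end{Cor}

\section{Arbitrary strongly outer automorphisms}

\begin{Dfn}
A unital \CA\ $B$ is \emph{tracially AF at} $\tau\in\T(B)$ if, for every finite $\F\subset B$ and $\ep>0$, there is an $(\F,\ep)$-model $D\subset B$ with $\tau(1_D)>1-\ep$.
\end{Dfn}

A trace $\tau$ is \emph{quasidiagonal} if there are unital completely positive maps $\phi_k\colon B\to M_{d_k}$ which are asymptotically multiplicative in norm, with ${\rm tr}\circ\phi_k\to\tau$ pointwise.

\begin{Lem}\label{LLift}
Let $C$ be a unital \CA\ of real rank zero, $I$ an ideal, and $\F\subset C$ finite. Every $(\F+I,\ep)$-model in $C/I$ is the image of an $(\F,\ep)$-model in $C$.
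\end{Lem}

\begin{proof}
By real rank zero, the given model lifts to a finite dimensional $D\subset C$, with unit $p$ and matrix units $e^s_{ij}$. Each $e^s_{11}Ie^s_{11}$ has an approximate unit of projections. Amplifying these gives an approximate unit $(k_\lambda)$ of $pIp$ consisting of projections which commute with $D$. For $x\in\F$ and $d\in D$, the norms of $(xp-d)(p-k_\lambda)$ and $(p-k_\lambda)(px-d)$ tend to the quotient norms of $xp-d$ and $px-d$. So $D(p-k_\lambda)$ works for large $\lambda$.
\end{proof}

\begin{Remark}\label{RLift}
Let $B$ be unital and simple with real rank zero. Then $B_\omega$ has real rank zero, and a model in $B_\omega$ for a subset of $B$ lifts to models in $B$ along $\omega$. If $M=\pi_\tau(B)''$, then $B_\omega$ maps onto the tracial ultrapower $M^\omega$ by Kaplansky's theorem. So, to prove that $B$ is tracially AF at $\tau$, it suffices to find the models in $M^\omega$.
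\end{Remark}

\begin{Lem}\label{LExact}
Let $B$ be a unital separable simple exact \CA\ of real rank zero. Then $B$ is tracially AF at every extreme trace which is quasidiagonal.
\end{Lem}

\begin{proof}
Let $\tau$ be such a trace. An amenable trace on an exact \CA\ generates a hyperfinite von Neumann algebra (\cite[Theorems 3.2.2 and 4.3.3]{Br}), so $M=\pi_\tau(B)''\cong\cR$. Fix $n\ge2$ and put $N=M\otimes M_n$, with $B\subset M\otimes1$. The inclusion $M\subset M^\omega$ extends to $N$. By Remark \ref{RLift}, it suffices to find models in $N$ whose units have trace $1-1/n$.

Let $g\in1\otimes M_n$ be a projection of trace $1-1/n$, and let $I$ be the kernel of the map from the norm ultrapower $N_\omega$ onto $N^\omega$. Take maps $\phi_k$ witnessing quasidiagonality, and embed $M_{d_k}$ unitally in $gNg$. This gives a unital homomorphism $\psi\colon B\to gN_\omega g$. It is nuclear. Indeed, an embedding $B\subset B(H)$ is nuclear by exactness, and $(\phi_k)\colon B\to\prod_kM_{d_k}$ extends to $B(H)$ by Arveson's theorem.

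Modulo $I$, the maps $\psi$ and $b\mapsto gb$ induce the same trace. They therefore extend to normal embeddings of $\cR$ in $gN^\omega g$, and so are unitarily conjugate. Conjugating the embeddings of the $M_{d_k}$, we may assume that $\psi(b)-gb\in I$ for all $b$. A quasicentral approximate unit and a diagonal argument give a positive contraction $h\in gIg$ which commutes with $\psi(B)$ and $gB$, and satisfies $(g-h)(\psi(b)-gb)=0$. With $x=(g-h)^{1/2}$ we get
$$
x^*bx=\psi(b)-h\psi(b)\qquad(b\in B).
$$

We claim that, on any finite subset of $B$, the map $h\psi(\cdot)$ can be approximated by $y^*(\cdot)y$ with $y\in(1-g)N_\omega g$. Since $h\psi(\cdot)=h^{1/2}\psi(\cdot)h^{1/2}$, it is approximated by $\eta\circ\kappa$, where $\kappa\colon B\to M_d$ is unital and completely positive, and $\eta\colon M_d\to gIg$ is completely positive. Write $\eta(e_{ij})=\sum_{l=1}^ds_{li}^*s_{lj}$ with $s_{lj}\in gIg$.

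Let $\rho$ be a pure state of $B$. As $\pi_\rho(B)$ contains no nonzero compact operators, Glimm's lemma for matrix-valued maps (\cite[Section II.5]{Dv}) gives $c_1,\dots,c_d\in B$ such that $[\rho(c_i^*bc_j)]_{i,j}$ is as close as we please to $\kappa(b)$ on the finite set. Excise $\rho$ (\cite{AAP}) and take a spectral projection. This gives a nonzero projection $q\in M$ with $qc_i^*bc_jq$ as close as we please to $\rho(c_i^*bc_j)q$.

Spectral projections of representatives of $\sum s_{lj}s_{lj}^*$ give a projection $f\in I$ with $fs_{lj}=s_{lj}$ for all $l,j$. Since $q(1-g)$ has positive trace and $f$ has trace zero, there are $r_1,\dots,r_d\in q(1-g)N_\omega$ with $r_l^*r_{l'}=\dt_{ll'}f$. Put $y=\sum_{l,j}c_jr_ls_{lj}$. Then $y\in(1-g)N_\omega g$, and $y^*by$ is close to $\sum_{i,j}\rho(c_i^*bc_j)\eta(e_{ij})$, hence to $\eta(\kappa(b))$. This proves the claim.

By a diagonal argument we may assume $y^*by=h\psi(b)$ for all $b$. Since $g$ commutes with $B$, we have $x^*By=0$. So $V=x+y$ satisfies $V^*bV=\psi(b)$. In particular $V^*V=g$, and multiplicativity of $\psi$ gives $bV=V\psi(b)$. Lift $V$ to partial isometries $V_k\in N$ with $V_k^*V_k=g$. The algebras $V_kM_{d_k}V_k^*$ are the required models.
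\end{proof}

\begin{thm}\label{TCrit}
Let $A$ be a unital separable simple \CA\ with $\tr(A)=0$, let $\af\in\Aut(A)$ be strongly outer, and put $B=A\rtimes_\af\Z$. The following are equivalent:
\begin{itemize}
\item[(1)] $\tr(B)=0$.
\item[(2)] $B$ is tracially AF at each extreme trace.
\end{itemize}
If $A$ is exact, they are also equivalent to:
\begin{itemize}
\item[(3)] Every extreme trace on $B$ is quasidiagonal.
\end{itemize}
\end{thm}

\begin{proof}
By Theorem \ref{TRok} and Remark \ref{RFacts}, $B$ is simple, has real rank zero, and has comparison of projections. Clearly (1) implies (2). It implies (3) by compressing to models and approximating their traces by rational ones. If $A$ is exact, so is $B$, and Lemma \ref{LExact} gives (3)$\Rightarrow$(2).

Assume (2). We first show that $B$ is tracially AF at every $\tau\in\T(B)$. Fix $\F$ and $\ep$, and let $\mu$ be the measure on the extreme boundary which represents $\tau$. The open sets $\{\sigma:\sigma(1_D)>1-\ep\}$, with $D$ an $(\F,\ep)$-model, cover this boundary. So there are finitely many models $D_l$ and disjoint Borel sets $Y_l$, of total measure greater than $1-\ep$, with $\sigma(1_{D_l})>1-\ep$ on $Y_l$. In the central decomposition of $\tau$, the $Y_l$ correspond to orthogonal central projections $c_l\in\pi_\tau(B)''$. Then $\bigoplus_lc_lD_l$ is an $(\F,\ep)$-model whose unit has trace greater than $(1-\ep)^2$. Now use Remark \ref{RLift}.

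By compactness of $\T(B)$, there are therefore $(\F,\ep)$-models $D_1,\dots,D_m$, with units $p_l$, such that $\min_l\tau(1-p_l)<\ep$ for all $\tau\in\T(B)$. Put
$$
a_l=\frac1n\sum_{j=0}^{n-1}\af^{-j}(E(1-p_l)).
$$
For all large $n$ we have $\min_l\tau(a_l)<\ep$ for every $\tau\in\T(A)$. Otherwise a cluster point of averages of traces would be an invariant trace $\tau'$ with $\tau'(E(1-p_l))\ge\ep$ for all $l$, although $\tau'\circ E\in\T(B)$.

Take $q_l$ from Lemma \ref{LBasic}(2). Then take $e$ from Proposition \ref{PTower}, for an admissible algebra containing the $q_l$. Put $z_l=\sum_{j=0}^{n-1}\af^j(eq_l)$. These are mutually orthogonal projections in $A_\omega\cap A'$, and $1-\sum_lz_l\in J_A$. Let $\tau$ be a limit trace of $B$. It is $\af$-invariant, and it factors through $E$ by Theorem \ref{TRok}. Hence
$$
\sum_l\tau(z_l(1-p_l))=n\sum_l\tau(eq_la_l)=\sum_l\tau(q_la_l)\le\ep,
\qquad\|[u,z_l]\|_{2,\tau}\le2/\sqrt n .
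$$
Let $n\to\infty$. A diagonal argument gives mutually orthogonal projections $z_l$ in $B_\omega/J_B$ which commute with $B$, add up to $1$, and satisfy $\tau(\sum_lz_lp_l)\ge1-\ep$ for all limit traces. So $\bigoplus_lz_lD_l$ is an $(\F,\ep)$-model in $B_\omega/J_B$. By Lemma \ref{LLift}, $B$ contains an $(\F,\ep)$-model $D$ with $\tau(1-1_D)<2\ep$ for all $\tau\in\T(B)$. Real rank zero and comparison in $B$ give (1).
\end{proof}

\begin{Cor}\label{CExact}
Let $A$ be a unital separable simple exact \CA\ with $\tr(A)=0$ which satisfies the UCT. Then $\tr(A\rtimes_\af\Z)=0$ for every strongly outer $\af\in\Aut(A)$.
\end{Cor}

\begin{proof}
The algebra $B=A\rtimes_\af\Z$ is simple and exact. It satisfies the UCT by the Pimsner--Voiculescu extension. Let $\tau\in\T(B)$. Since $\tr(A)=0$, the algebra $\pi_\tau(A)''$ is hyperfinite. Since $\tau=\tau\circ E$, the algebra $\pi_\tau(B)''\cong\pi_\tau(A)''\rtimes\Z$ is injective. So $\tau$ is faithful and amenable. Every faithful amenable trace on a separable exact \CA\ satisfying the UCT is quasidiagonal; this is Gabe's extension (\cite{Gb}) of the theorem of Tikuisis, White and Winter (\cite{TWW}). Apply Theorem \ref{TCrit}.
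\end{proof}

\begin{Remark}\label{RUCT}
There are non-nuclear algebras satisfying these hypotheses (\cite{Da}). The UCT is used only to verify condition (3) of Theorem \ref{TCrit}. A recent preprint of Lin (\cite[Theorem 1.3]{Ln26}) asserts quasidiagonality of all traces on unital finite separable simple nuclear \CA s. Granting this, the UCT can be omitted for nuclear $A$. We do not use that result, and we leave open the exact case without the UCT.
\end{Remark}

\section{Examples}

Let $Q$ be the universal UHF-algebra. Let $\gamma\in\Aut(Q)$ be an infinite tensor product of conjugations by cyclic permutation matrices, with each size occurring infinitely often. For every automorphism $\af_1$ of a unital \CA, $\af_1\otimes\gamma$ has exact cyclic towers.

Our first example uses the group $\Gamma=\Z^3\rtimes SL_3(\Z)$ of affine maps of $\Z^3$. Put $X=\{0,1\}^3$. For $g\in\Gamma$ and $x\in X$, define $g\cdot x\in X$ and $g|_x\in\Gamma$ by
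$$
g(x+2y)=g\cdot x+2\,g|_x(y)\qquad(y\in\Z^3).
$$
Let $\Sigma$ consist of the maps $y\mapsto My+v$, where $v\in X$ and $M$ is the identity or an elementary matrix $1+e_{ij}$. It generates $\Gamma$, and $g|_x\in\Sigma$ whenever $g\in\Sigma$. The group $\Gamma$ has property (T) (\cite[Example 1.7.4]{BHV}). So there is $\kappa>0$ such that, in every unitary representation,
\begin{equation}\label{eT}
\sum_{g\in\Sigma}\|g\xi-\xi\|^2\ge\kappa^2\|\xi\|^2
\end{equation}
for all $\xi$ orthogonal to the invariant vectors.

Since $(gh)|_x=g|_{h\cdot x}\,h|_x$, the formula $s(g)=\sum_xg|_x\otimes e_{g\cdot x,x}$ defines a unital homomorphism $s\colon C^*(\Gamma)\to C^*(\Gamma)\otimes M_8$. For a representation $\sigma$, write $s^*\sigma=(\sigma\otimes\id)\circ s$. Let $\pi_n$ be the permutation representation on $\ell^2((\Z/2^n)^3)$. The map $\dt_y\otimes\dt_x\mapsto\dt_{x+2y}$ shows that $s^*\pi_n\cong\pi_{n+1}$.

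By Fourier transform, $\pi_n=\sigma_0\oplus\dots\oplus\sigma_n$, where $\sigma_j$ acts on the span of the characters of order exactly $2^j$. Each $\sigma_j$ is irreducible, because $SL_3(\Z)$ permutes these characters transitively. The representation $\sigma_0=\pi_0$ is trivial, $\dim\sigma_n\to\infty$, and
\begin{equation}\label{eSig}
s^*\sigma_0\cong\sigma_0\oplus\sigma_1,\qquad s^*\sigma_n\cong\sigma_{n+1}\quad(n\ge1).
\end{equation}

\begin{Lem}\label{LObs}
Let $B$ be a unital \CA. Suppose it contains a unitary representation of $\Gamma$, a unital system of matrix units $e_{xy}$, indexed by $X\cup\{\infty\}$, which commute with $\Gamma$, and a unitary $u$ with
\begin{equation}\label{eRel}
ugu^*=\sum_{x\in X}g|_x\,e_{g\cdot x,x}+e_{\infty\infty}\qquad(g\in\Gamma).
\end{equation}
Then there is no nonzero homomorphism $B\to\prod_kM_{d_k}/\bigoplus_kM_{d_k}$.
\end{Lem}

\begin{proof}
Suppose there is one. Cutting down and passing to a subsequence, we may assume it is unital. Lift $g$ and $u$ to unitaries $\phi_k(g)$ and $u_k$, and lift the matrix units to unital systems $e^k_{xy}$. For a nonzero finite dimensional unitary representation $\sigma$ on $H_\sigma$, put
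$$
\lambda_k(\sigma)=\min_{\|T\|_2=1}\Big(\sum_{g\in\Sigma}\|\phi_k(g)T-T\sigma(g)\|_2^2\Big)^{1/2},
$$
where $T\colon H_\sigma\to{\mathbb C}^{d_k}$ and $\|\cdot\|_2$ is the unnormalized Hilbert--Schmidt norm. Put $L=3|\Sigma|^{1/2}$, and fix $\eta>0$ with $4L\eta\le\kappa$ and $2\eta|\Sigma|<\kappa^2$.

\emph{Step 1. For all large $k$, no $\sigma$ has $\eta\le\lambda_k(\sigma)\le\kappa/2$.} Otherwise choose such representations $\sigma^{(k)}$ along a subsequence. Let $H_k$ be the corresponding spaces of Hilbert--Schmidt operators. The unitaries $W_k(g)\colon T\mapsto\phi_k(g)T\sigma^{(k)}(g)^*$ are asymptotically multiplicative in operator norm. So they define a unitary representation $W$ of $\Gamma$ in $\prod_kB(H_k)/\bigoplus_kB(H_k)$. By (\ref{eT}), the spectrum of $\sum_{g\in\Sigma}(1-W(g))^*(1-W(g))$ misses $(0,\kappa^2)$. But $\lambda_k(\sigma^{(k)})^2$ is an eigenvalue of the $k$-th term of a lift of this element. Any cluster point of these eigenvalues is in its spectrum, a contradiction.

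\emph{Step 2. There are $\dt_k\to0$ with $\lambda_k(s^*\sigma)\le L(\lambda_k(\sigma)+\dt_k)$ for all $\sigma$.} By (\ref{eRel}),
$$
g\,u^*e_{xz}=u^*e_{g\cdot x,z}\;g|_x\qquad(x\in X,\ z\in X\cup\{\infty\}).
$$
Let $\dt_k$ be the largest operator norm error in the lifts of these identities for $g\in\Sigma$. Let $T$ attain $\lambda_k(\sigma)$. There are nine indices, so $\|e^k_{zz}T\|_2\ge1/3$ for some $z$. Define $T'$ on $H_\sigma\otimes\ell^2(X)$ by $T'(\xi\otimes\dt_x)=u_k^*e^k_{xz}T\xi$. Then $\|T'\|_2\ge\sqrt8/3$. For $g\in\Sigma$, the $x$-th block of $\phi_k(g)T'-T'(s^*\sigma)(g)$ is
$$
\phi_k(g)u_k^*e^k_{xz}T-u_k^*e^k_{g\cdot x,z}T\sigma(g|_x).
$$
Since $g|_x\in\Sigma$, its Hilbert--Schmidt norm is at most $\dt_k+\lambda_k(\sigma)$. Summing over $x$ and $g$ proves the estimate.

\emph{Step 3. $\lambda_k(\sigma_1)\to0$.} We have $gu^*e_{\infty\infty}=u^*e_{\infty\infty}$. So unit vectors in the range of $u_k^*e^k_{\infty\infty}$ are almost invariant, and $\lambda_k(\sigma_0)\to0$. For $\sigma=\sigma_0$, the operator $T'$ of Step 2 is an isometry times a scalar which is at least $1/3$. Restrict it to the summand $\sigma_1$ of $s^*\sigma_0$.

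\emph{Step 4.} Fix $k$ so large that Step 1 applies, $\dt_k<\eta$ and $\lambda_k(\sigma_1)<\eta$. If $n\ge1$ and $\lambda_k(\sigma_n)<\eta$, then (\ref{eSig}) and Step 2 give $\lambda_k(\sigma_{n+1})<2L\eta\le\kappa/2$. By Step 1, $\lambda_k(\sigma_{n+1})<\eta$. Thus $\lambda_k(\sigma_n)<\eta$ for all $n\ge1$, with $k$ fixed.

Let $T$ attain $\lambda_k(\sigma_n)$, and put $T_g=\phi_k(g)T\sigma_n(g)^*$ for $g\in\Sigma$. By the Powers--St\o rmer inequality,
$$
\big\|\sigma_n(g)|T|\sigma_n(g)^*-|T|\big\|_2^2\le\|T_g^*T_g-T^*T\|_1\le2\eta .
$$
The invariant vectors of ${\rm Ad}\,\sigma_n$ are the scalars. Since $|T|$ has rank at most $d_k$, its projection onto the scalars has squared norm at most $d_k/\dim\sigma_n$. So (\ref{eT}) gives
$$
\kappa^2(1-d_k/\dim\sigma_n)\le2\eta|\Sigma| .
$$
For large $n$ this contradicts the choice of $\eta$.
\end{proof}

\begin{thm}\label{TEx0}
There are a unital separable simple \CA\ $A$, with $\tr(A)=0$ and a unique tracial state, and $\af\in\Aut(A)$ with exact cyclic towers, such that $A\rtimes_\af\Z$ is not MF. In particular, $A\rtimes_\af\Z$ is not quasidiagonal and has infinite tracial rank.
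\end{thm}

\begin{proof}
Let $C$ be the image of $C^*(\Gamma)$ under $\bigoplus_n\pi_n$. Since $s^*\pi_n\cong\pi_{n+1}$ and $\pi_0\subset\pi_1$, the map $s$ induces an injective homomorphism $C\to C\otimes M_8$. Define
$$
\mu\colon C\to C\otimes M_9,\qquad\mu(c)=s(c)+\pi_0(c)\,1\otimes e_{\infty\infty}.
$$
Let $U=M_9\otimes M_9\otimes\cdots$ and $A_0=C\otimes U$. Identifying $M_9\otimes U$ with $U$, we get an injective unital endomorphism $\beta=\mu\otimes\id_U$ of $A_0$. Let $A_1=\varinjlim(A_0,\beta)$. Thus $A_1\supset A_0$ has an automorphism $\af_1$ extending $\beta$, and $\bigcup_i\af_1^{-i}(A_0)$ is dense. The endomorphism $\beta$ acts as the shift on $1\otimes U$. So the closure $\tilde U$ of $\bigcup_i\af_1^{-i}(1\otimes U)$ is a UHF-algebra.

Put $p_k=1-1\otimes(1-e_{\infty\infty})^{\otimes k}\in1\otimes U$. It commutes with $\beta^k(A_0)$, and $1-p_k$ has trace $(8/9)^k$ in $\tilde U$. By induction on $k$, the map $(1-p_k)\beta^k$ is the $k$-fold iterate of $s$ tensored with $\id_U$, and
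$$
p_k\beta^k(a)=1\otimes(\rho_k\otimes\id_U)(a)\qquad(a\in A_0),
$$
where $\rho_1=\pi_0$ and $\rho_{k+1}\cong\pi_k\oplus\rho_k^{\oplus9}$. Hence $\af_1^{-i-k}(p_k)\in\tilde U$ commutes with $\af_1^{-i}(A_0)$ and compresses it into $\tilde U$. Moreover, a nonzero element of $\af_1^{-i}(A_0)$ has nonzero compression for large $k$, because $\bigoplus_n\pi_n$ is faithful on $C$.

It follows that every nonzero element of $\af_1^{-i}(A_0)$ is full in $A_1$, so $A_1$ is simple. It also follows that $A_1$ has a unique trace, and that for each nonzero $b\in(A_1)_+$ there is a nonzero projection $r\in\tilde U$ with $[r]\le[b]$. Comparison in $\tilde U$ gives $[1-\af_1^{-i-k}(p_k)]\le[r]$ for large $k$. Since corners of $\tilde U$ are AF, $\tr(A_1)=0$.

Put $A=A_1\otimes Q$ and $\af=\af_1\otimes\gamma$. Then $A$ is simple, has a unique trace, and $\tr(A)=0$. In $A\rtimes_\af\Z$, the copy of $\Gamma$ in $C$, the first tensor factor of $U$, and $u$ satisfy (\ref{eRel}). By Lemma \ref{LObs}, $A\rtimes_\af\Z$ is not MF. Finally, a unital separable simple algebra of finite tracial rank is MF: compress to the approximating subalgebras and take irreducible representations of these.
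\end{proof}

\begin{Cor}
The hyperfinite ${\rm II}_1$ factor contains a unital separable simple $C^*$-subalgebra which is not MF.
\end{Cor}

\begin{proof}
By Theorem \ref{TRok}, the simple algebra $B=A\rtimes_\af\Z$ of Theorem \ref{TEx0} has a unique trace $\tau$. As in Corollary \ref{CExact}, $\pi_\tau(B)''$ is injective. It is a ${\rm II}_1$ factor with separable predual, so it is isomorphic to $\cR$.
\end{proof}

In tracial rank one there is a different obstruction, which already occurs for nuclear algebras.

\begin{thm}\label{TEx1}
There are a unital simple AH-algebra $A$ with no dimension growth, so that $\tr(A)\le1$, and $\af\in\Aut(A)$ with exact cyclic towers, such that $A\rtimes_\af\Z$ has infinite tracial rank.
\end{thm}

\begin{proof}
Let $Y={\mathbb T}\times[\frac13,\frac23]$ and $h(z,t)=(e^{2\pi it}z,t)$. Choose finite orbits $O_1,O_2,\dots$ such that every tail of the sequence has dense union. Choose integers $l_k$ with $\sum_k|O_k|/l_k<\infty$. Put $m_1=1$, $m_{k+1}=m_k(l_k+|O_k|)$ and $C_k=C(Y,M_{m_k})$, with connecting maps
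$$
f\longmapsto{\rm diag}\big(f^{\oplus l_k},\ (f(y))_{y\in O_k}\big).
$$
Let $v_k$ be the permutation matrix of $h|_{O_k}$, and put $w_1=1$ and $w_{k+1}=w_k\otimes(1_{l_k}\oplus v_k)$. The automorphisms $f\mapsto w_k(f\circ h^{-1})w_k^*$ are compatible with the connecting maps. They define an automorphism $\af_1$ of the limit $A_1$, which is simple (\cite{Go}). Put $A=A_1\otimes Q$, $\af=\af_1\otimes\gamma$ and $B=A\rtimes_\af\Z$. By Gong's theorem, simple AH-algebras with no dimension growth have $\tr\le1$ (\cite{G}), so $\tr(A)\le1$.

Traces on $C_k$ are probability measures on $Y$. Restriction from $C_{k+1}$ to $C_k$ is $\nu\mapsto(1-\ep_k)\nu+\ep_k\nu_k$, where $\nu_k$ is uniform on $O_k$ and $\sum_k\ep_k<\infty$. So $\T(A)$ is affinely and equivariantly identified with the probability measures on $Y$. The trace corresponding to $\nu$ restricts on $C_k$ to $c_k\nu+\nu_k'$, where the constant $c_k>0$ and the invariant measure $\nu'_k$ do not depend on $\nu$. Because of the exact cyclic towers, every trace on $B$ factors through $E$. Let $\tau_t\in\T(B)$ correspond to Lebesgue measure on ${\mathbb T}\times\{t\}$. For irrational $t$ this measure is ergodic, so $\tau_t$ is extreme.

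The algebra $B$ is an inductive limit of matrix algebras over $C(Y)\rtimes_h\Z$. By the Pimsner--Voiculescu sequence, restriction from $C(Y)\rtimes_h\Z$ to any one of its rotation algebra fibres is an isomorphism on $K_0$. So its $K_0$-group is generated by the unit and a continuous family $g$ of Rieffel projections, of trace $t$ in the fibre over $t$ (\cite{Ri}). Consequently $t\mapsto\tau_t(q)$ is affine for every projection $q\in B$. It is strictly increasing for $q=g$, taken in the first stage.

Fix an irrational $t$ which is the midpoint of $t_-<t_+$ in $[\frac13,\frac23]$, and fix $c$ with $\tau_t(g)<c<\tau_{t_+}(g)$. Suppose that $B$ has finite tracial rank. Choose approximating subalgebras $D_n$, for larger and larger finite sets, whose units $p_n$ satisfy $\sup_\tau\tau(1-p_n)\to0$. Choose projections $g_n\in D_n$ with $\|g_n-p_ngp_n\|\to0$. The normalized rank of $g_n$ is constant on each connected summand of $D_n$. Let $z_n$ be the sum of the units of the summands on which it exceeds $c$.

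The sequence $(z_n)$ is central in $B$ and $\tau_t$ is a factor trace, so $\tau_t(z_ng)-\tau_t(z_n)\tau_t(g)\to0$. On the other hand, $\tau_t(z_ng)\ge c\,\tau_t(z_n)-o(1)$. Hence $\tau_t(z_n)\to0$. By affineness, $\tau_{t_+}(z_n)\le2\tau_t(z_n)\to0$. But then
$$
\tau_{t_+}(g)\le c+\tau_{t_+}(z_n)+o(1)\longrightarrow c,
$$
contrary to the choice of $c$.
\end{proof}

\end{document}
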